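\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{cor}{Corollary}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\f}{\mathbf f}
\renewcommand{\O}{\mathcal O}
\newcommand{\Om}{\mathfrak O}
\newcommand{\I}{\mathcal I}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\eps}{\epsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Optimal sup-norm bounds for principal congruence types on compact arithmetic surfaces}
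\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Om$ be a maximal order in an indefinite rational quaternion division algebra, and let $\phi$ be a holomorphic Hecke eigenform that generates a representation $\rho$ under the adelic units of an order containing $\Z+M\Om$. We prove that $\|\phi\|_\infty\ll (M\dim\rho)^{1/2+\eps}\|\phi\|_2$. The exponent is best possible both in $M$ and in $\dim\rho$. For the orders $\Z+M\Om$, of index $N=M^3$, this replaces Saha's bound $N^{1/3+\eps}$ by the optimal $N^{1/6+\eps}$. For Maass forms the same holds under the Ramanujan conjecture, and unconditionally with $9/16$ in place of $1/2$.

For holomorphic forms of conductor $C$ we give two applications. Forms of minimal type have sup-norm $O(C^{1/8+\eps})$, as they do on $\GL_2$. Newforms of level $C=q^4$, with $q$ odd, satisfy the conjectured bound $C^\eps$ in mean square along every great circle in every fibre of the congruence covering.
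\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Fix an indefinite quaternion division algebra $D$ over $\Q$, of reduced discriminant $d$, and a maximal order $\Om$. For an order $\O\subseteq\Om$ put $N=[\Om:\O]$ and $K_\O=\prod_p\O_p^\times$, and let $N_1$ be the least positive integer with $N\mid N_1^2$. Let $\phi$ lie in an irreducible unitary automorphic representation $\pi$ of $D^\times(\A)$. Following Saha \cite{Saha}, we say that $\phi$ is of \emph{$(K_\O,\rho)$-type} if its right translates under $K_\O$ span a copy of the representation $\rho$. The sup-norm problem in the level aspect asks how large $\|\phi\|_\infty/\|\phi\|_2$ can be in terms of $\O$ and $\rho$.

For newforms on Eichler orders, Templier \cite{Templier} lowered the trivial bound $N^{1/2+\eps}$ to $N^{11/24+\eps}$, and Marshall \cite{Marshall} proved the local bound $N_1^{1/2+\eps}$. Saha \cite[Theorem 1]{Saha} treated all orders and all types by amplification, and obtained
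\begin{equation}\label{e:saha}
\|\phi\|_\infty\ll N^\eps\min\bigl(\max(N^{1/3},N_1^{1/2}),N^{11/24}\bigr)\dim(\rho)^{1/2}\|\phi\|_2 .
\end{equation}
Stronger results are now known for newforms of trivial character. Hu and Saha \cite{HuSaha} reached $N^{5/24+\eps}$ in the depth aspect, and Khayutin, Nelson and Steiner \cite{KNS} reached $N^{1/4+\eps}$ for squarefree $N$. See \cite{AssingToma} for a treatment of the amplification method through localized vectors. None of these exponents is expected to be the truth for newforms.

On $\GL_2$ the Whittaker expansion sometimes gives the exact answer. For example, forms of minimal type and conductor $C$ have sup-norm $C^{1/8+o(1)}$ \cite{HNS}, while \eqref{e:saha} gives only $C^{1/6+\eps}$ for their counterparts on $D^\times$. In this paper we find a substitute for the Whittaker expansion on $D^\times$ that applies to arbitrary types.

\subsection{The main result}
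Put $\theta=0$ if $\pi$ satisfies the Ramanujan conjecture at the finite places, and $\theta=1/16$ otherwise. By Deligne's theorem, $\theta=0$ whenever $\pi_\infty$ is a discrete series representation. If $\phi$ has weight $k$ and $\pi_\infty$ has Laplace eigenvalue $\lambda_\infty$, put
\[
C_\infty=1+|k|+(4\lambda_\infty+k^2).
\]
Thus $C_\infty\asymp k$ for holomorphic forms, and $C_\infty\asymp1+\lambda_\infty$ for Maass forms of weight zero. All implied constants may depend on $D$ and $\eps$.

\begin{thmA}
Let $\O\subseteq\Om$ be any order, and let $M$ be the exponent of the finite group $\Om/\O$. If $\phi\in\pi$ has weight $k$ and is of $(K_\O,\rho)$-type, then
\[
\|\phi\|_\infty\ll\bigl(M\dim(\rho)\,C_\infty^{1/2}\bigr)^{1/2+\theta+\eps}\|\phi\|_2 .
\]
\end{thmA}

\begin{cor}
Suppose that $\theta=0$ and that $C_\infty$ is bounded.
\begin{enumerate}
\item For every order, $\|\phi\|_\infty\ll (N_1\dim\rho)^{1/2+\eps}\|\phi\|_2$. In particular the exponent of $N$ is $1/4$ when $N$ is a square.
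\item For $\O=\Z+M\Om$ we have $\|\phi\|_\infty\ll N^{1/6+\eps}\dim(\rho)^{1/2+\eps}\|\phi\|_2$.
\item Neither exponent in \textup{(2)} can be lowered.
\end{enumerate}
\end{cor}

So for holomorphic forms and principal congruence orders, the exponent $1/3$ in \eqref{e:saha} can be replaced by $1/6$ and by nothing smaller. For Maass forms we get $3/16$ unconditionally.

\subsection{Minimal vectors and newforms}
In the next two statements $\pi_p$ is one-dimensional for $p\mid d$, the form $\phi$ has weight $k$, and $C$ is the part of the conductor of $\pi$ that is prime to $d$. We take $\phi$ to be spherical at the primes $p\nmid dC$.

\begin{thmB}
Suppose that $\pi$ has trivial central character, that $C$ is the fourth power of an odd integer, and that at each $p\mid C$ the form $\phi$ is a minimal vector or a $p$-adic microlocal lift, as in \cite[\S\S3.4--3.5]{Saha}. Then
\[
\|\phi\|_\infty\ll_{C_\infty}C^{1/8+\theta/4+\eps}\|\phi\|_2 .
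\]
If instead $\phi$ is a newform with arbitrary central character and $C$ is a square, then $\|\phi\|_\infty\ll_{C_\infty}C^{1/4+\theta/2+\eps}\|\phi\|_2$.
\end{thmB}

The corresponding exponents in \cite{Saha} are $1/6$ and, for primitive central character, $1/3$. Both are improved for either value of $\theta$.

On a compact surface one expects newforms to be bounded by $C^\eps$. We prove this in mean square over small sets, with no average over the form or the base point. Let $q$ be odd and prime to $d$. For $p\mid q$ identify $\Om_p$ with $M_2(\Z_p)$, and let $\O$ be the Eichler order of level $q^4$ consisting of the elements that are diagonal modulo $q^2$. Choose any $\beta_p\in\Z_p^\times$, and give the torus
\[
T=\prod_{p\mid q}\bigl(\Z_p+\Z_p\mat{0}{1}{\beta_p}{0}\bigr)^\times
\]
its probability Haar measure.

\begin{thmC}
Suppose that $\pi$ has trivial central character, that $C=q^4$, and that $\phi$ is a $K_\O$-invariant newform in $\pi$. Then for every $g\in D^\times(\A)$,
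\[
\int_T|\phi(gt)|^2\,dt\ll_{C_\infty}C^{\theta+\eps}\|\phi\|_2^2 .
\]
\end{thmC}

The fibre $K_\Om/K_\O$ of the congruence covering is a sphere modulo $q^2$, with about $C$ points. The orbits in Theorem C are great circles on it, with about $C^{1/2}$ points. The theorem is therefore a level-aspect form of the geodesic restriction problem \cite{MarshallGeod}, with the conjecturally correct exponent when $\theta=0$.

\subsection{Key ideas}
The theta correspondence writes $|\phi(g)|^2$ as the inner product, on $\SL_2$, of a quaternary theta function with a vector in the Jacquet--Langlands lift of $\pi$. Steiner \cite{Steiner}, Khayutin--Steiner \cite{KS} and Khayutin--Nelson--Steiner \cite{KNS} bound such inner products by the $L^2$-norm of the theta function, that is, by a fourth moment over a family. This is wasteful when a type occurs in $\pi$ with large multiplicity, because the other members of the family then dominate the moment.

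We unfold the inner product instead. Theorem A reduces to the case in which a principal congruence subgroup of level $q$ acts on $\phi$ by a character. Such a character is additive, so the Schwartz function that detects it is a translate, under the Heisenberg group, of one \emph{fixed} Schwartz function. The Weil representation moves the translation parameter linearly. Hence at every point of the fundamental domain the theta function has essentially $O(1)$ terms, whereas the cusp form has about $q$. The norms that occur are values of monic quadratic polynomials, and we sum the Hecke eigenvalues over these values with absolute values. At the ramified places we need only the unitarity of the Kirillov model, so the local representations never have to be classified.

Two ingredients are due to Nelson. He unfolded theta integrals in order to compute values of forms on Shimura curves \cite{NelsonEval}, and he showed that Hecke eigenvalues along quadratic polynomials control mass equidistribution on compact surfaces \cite{NelsonQuad}. Our way of viewing characters as localization in phase space comes from \cite{NV}.

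\subsection{Additional remarks}
We do not prove the pointwise bound $C^\eps$ for newforms or minimal vectors. For newforms of trivial character our pointwise bound is only the local bound, so it does not improve \cite{HuSaha} or \cite{KNS}. The examples showing that $1/6$ is optimal are oldforms. For Maass forms the optimal exponents remain conditional on the Ramanujan conjecture.

\section{Hecke eigenvalues along a quadratic polynomial}

Let $\sigma$ be a unitary cuspidal representation of $\GL_2(\A)$, of analytic conductor $\mathfrak c$, unramified at the primes not dividing $q$. For $(m,q)=1$ let $\lambda(m)$ be the coefficient of $m^{-s}$ in $L(s,\sigma)$. Define $\theta$ as above. We use the standard bound
\begin{equation}\label{e:eighth}
\sum_{m\le Y,\ (m,q)=1}|\lambda(m)|^8\ll\mathfrak c^\eps Y^{1+\eps}.
\end{equation}
To recall why it holds, let $A_p$ be the larger absolute value of the two Satake parameters. Then $A_p\le p^{7/64}$ by \cite[Appendix 2]{Kim}, and $A_p^8\ll1+|\lambda(p^4)|^2$. So for $s>1$,
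\[
\sum_{j\ge1}|\lambda(p^j)|^8p^{-js}\ll(1+|\lambda(p^4)|^2)p^{-s}.
\]
It follows that $\sum|\lambda(m)|^8m^{-s}$ is at most a fixed power of $\zeta(s)L(s,\mathrm{sym}^4\sigma\times\mathrm{sym}^4\tilde\sigma)$. For fixed $s>1$ this is $O(\mathfrak c^\eps)$, by the automorphy of $\mathrm{sym}^4\sigma$ \cite{Kim} and Li's upper bound for Rankin--Selberg $L$-functions \cite{Li}.

For a non-zero integer $m$, let $m^\flat$ be the largest positive divisor of $m$ that is prime to $q$.

\begin{proposition}\label{p:quad}
Uniformly for $\delta\in\Z$ and $Z\ge1$,
\[
\sum_{\substack{\tau\in\Z\\0<|\tau^2+\delta|\le Z}}\frac{|\lambda((\tau^2+\delta)^\flat)|}{\sqrt{(\tau^2+\delta)^\flat}}\ll(qZ\mathfrak c)^\eps Z^\theta .
\]
\end{proposition}

\begin{proof}
We may restrict to $\tau\ge0$. Write $|\tau^2+\delta|=em$ with $e\mid q^\infty$ and $(m,q)=1$. There are $O((qZ)^\eps)$ choices for $e$ and for a dyadic range $Y\le m<2Y$. Fix such a choice, and let $\tau_0$ be one of the corresponding values of $\tau$.

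Any other value satisfies $|\tau^2-\tau_0^2|\le4eY$, so $|\tau-\tau_0|\le2\sqrt{eY}$. If $p^j\,\|\,e$, then $p^{\lceil j/2\rceil}$ divides $\tau-\tau_0$ or $\tau+\tau_0$. Hence $\tau$ lies in one of $O(q^\eps)$ residue classes to a modulus that is at least $\sqrt e$. This leaves $O(q^\eps Y^{1/2})$ values of $\tau$, and each $m$ arises from at most two of them.

Under the Ramanujan conjecture these values contribute $O((qZ)^\eps)$. In general, H\"older's inequality and \eqref{e:eighth} bound their contribution by
\[
(qZ\mathfrak c)^\eps\,Y^{-1/2}\,Y^{1/8}\,(Y^{1/2})^{7/8}=(qZ\mathfrak c)^\eps\,Y^{1/16}.\qedhere
\]
\end{proof}

\section{The main theorem and its applications}

\subsection{Basic notations}
Write $G=D^\times$, let $G'$ be its quotient by the centre, and let $G^1$ be the kernel of the reduced norm. Put $\langle x,y\rangle=\tr(x\bar y)$ and $x^0=x-\frac12\tr x$. Let $D^0$ and $\Om^0$ denote the elements of trace zero. Let $\psi=\prod\psi_v$ be the standard character of $\Q\backslash\A$. Identify $D_\infty$ with $M_2(\R)$, with its Euclidean norm, and $\Om_p$ with $M_2(\Z_p)$ for $p\nmid d$. Put
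\[
n(x)=\mat1x01,\qquad a(y)=\mat y001,\qquad t(y)=\mat y00{y^{-1}},\qquad w=\mat01{-1}0 .
\]
Let $K_p=\Om_p^\times$ and $K_p(q)=K_p\cap(1+q\Om_p)$, and put $K^1_p(q)=K_p(q)\cap G^1(\Q_p)$. We write $K(q)$ and $K^1(q)$ for the products over all primes.

Fix a Haar measure on $G'(\R)$, and give the image of $K_p$ in $G'(\Q_p)$ volume one. The norm $\|\phi\|_2$ is taken over the compact space $G'(\Q)\backslash G'(\A)$. Normalize the measure on $G^1(\Q_v)$ so that the map to $G'(\Q_v)$ locally preserves measure. A form has weight $k$ if $\phi(g\exp(\vartheta w))=e^{ik\vartheta}\phi(g)$.

\subsection{Statement of the main theorem}

\begin{theorem}\label{t:main}
Let $\phi\in\pi$ have weight $k$. Suppose that $K^1(q)$ acts on $\phi$ through a character that is trivial on $K^1(q^2)$. Then
\[
\|\phi\|_\infty\ll\bigl(qC_\infty^{1/2}\bigr)^{1/2+\theta+\eps}\|\phi\|_2 .
\]
\end{theorem}

The proof occupies Section \ref{s:theta}. The characters in question have the following shape.

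\begin{lemma}\label{l:char}
A character of $K_p^1(q)$ that is trivial on $K^1_p(q^2)$ agrees on $K^1_p(2q)$ with $x\mapsto\psi_p(\langle\xi,x\rangle)$, for some $\xi\in(2dq^2)^{-1}\Om_p^0$.
\end{lemma}

\begin{proof}
We may assume $p\mid q$. The map $x\mapsto x-1$ embeds $K^1_p(q)/K^1_p(q^2)$ in $q\Om_p/q^2\Om_p$. So the character is $\psi_p(\langle\xi',x-1\rangle)$, where $q^2\xi'$ lies in the dual lattice of $\Om_p$. That lattice is contained in $d^{-1}\Om_p$, and its elements have integral trace. For $x\in K^1_p(2q)$ we have $\tr(x-1)=-\nr(x-1)\in4q^2\Z_p$. Hence we can replace $\xi'$ by its trace-zero part.
\end{proof}

\subsection{Arbitrary orders and types}
Let $\varphi$ denote Euler's function.

\begin{lemma}\label{l:type}
Let $j\ge0$ and let $\rho$ be an irreducible smooth representation of $K_p(p^j)$. There is an integer $l\ge j$ such that $K^1_p(p^l)$ acts through a character trivial on $K^1_p(p^{2l})$, and
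\[
\varphi(p^l)\le c_p\,p^j\dim\rho .
\]
Here $c_p$ depends only on $p$, and $c_p=1$ if $p\nmid d$.
\end{lemma}

\begin{proof}
Let $m\ge2j$ be minimal such that $\rho$ is trivial on $K^1_p(p^m)$, and put $l=m-j$. Commutators of $K_p(p^j)$ with $K^1_p(p^l)$ lie in $K^1_p(p^m)$. By Schur's lemma $K^1_p(p^l)$ acts through a character, which is trivial on $K^1_p(p^{2l})$ because $2l\ge m$. If $m=2j$ we are done. Otherwise $\rho$ is non-trivial on $K_p^1(p^{m-1})$, and we must bound $\dim\rho$ from below.

Suppose that $p\nmid d$. The group $K^1_p(p^{m-1})/K^1_p(p^m)$ is $\mathfrak{sl}_2(\mathbb F_p)$ or $\SL_2(\mathbb F_p)$, so it is generated by the $K_p$-conjugates of $n(p^{m-1})$. After conjugating $\rho$ we may assume that $\rho(n(p^{m-1}))\ne1$. The restriction of $\rho$ to $n(p^j\Z_p)$ then contains a character $n(x)\mapsto\psi_p(bx/p^m)$ with $b$ a unit. Conjugation by the elements $a(y)\in K_p(p^j)$ produces at least $(1-1/p)p^{m-2j}$ distinct characters. This is the required bound.

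Suppose that $p\mid d$. Constants may now depend on $p$, so we may assume $m\ge4$. Put $i=\lceil m/2\rceil$, and extend $|\cdot|_p$ to the division algebra $D_p$. By Lemma \ref{l:char}, the restriction of $\rho$ to $K^1_p(2p^i)$ contains a character $\psi_p(\langle\xi,\cdot\rangle)$ with $\xi\in D_p^0$ and $|\xi|_p\asymp p^m$. If $x\in K_p(p^j)$ fixes this character, then $|x\xi-\xi x|_p\ll p^i$. Write $x=x_1+x_2$, where $x_1\in\Q_p(\xi)$ and $x_2$ anticommutes with $\xi$. The condition says that $|x_2|_p\ll p^{i-m}$, which holds on a proportion $O(p^{2(i-m+j)})$ of $K_p(p^j)$. So the character has $\gg p^{m-2j}$ conjugates.
\end{proof}

\begin{proof}[Proof of Theorem A]
We have $K(M)\subseteq K_\O$. Decompose the span of the $K(M)$-translates of $\phi$ into orthogonal irreducible pieces $\rho_i$, and write $\phi=\sum\phi_i$ accordingly. Each $\phi_i$ has weight $k$, and $\sum\dim\rho_i\le\dim\rho$. Apply Lemma \ref{l:type} to the local factors of $\rho_i$. It shows that Theorem \ref{t:main} applies to $\phi_i$ with a modulus $q$ satisfying $\varphi(q)\ll M\dim\rho_i$. Now sum over $i$ and use the Cauchy--Schwarz inequality.
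\end{proof}

\begin{proof}[Proof of the Corollary and of Theorem B]
Saha proves in \cite[\S3.7]{Saha} that every order of index $N$ is conjugate under $G(\A_\f)$ to an order $\O'\subseteq\Om$ for which the exponent of $\Om/\O'$ divides $N_1$. Right translation preserves both norms of $\phi$, so (1) follows. In (2) we have $N=M^3$.

For (3), fix a holomorphic $\pi$ with trivial central character and a $K_\Om$-fixed vector, and let $(M,d)=1$. The lowest weight vectors fixed by $K_{\Z+M\Om}$ form a space $V$ of dimension $M\prod_{p\mid M}(1+1/p)$. If $(\phi_i)$ is an orthonormal basis of $V$, then $\sum|\phi_i(g)|^2\gg\dim V$ for some $g$. The form $\phi=\sum\overline{\phi_i(g)}\phi_i$ satisfies $\|\phi\|_\infty\gg M^{1/2}\|\phi\|_2$. Viewing $\phi$ as a form of trivial type for $\Z+M\Om$ shows that $1/6$ is optimal. Viewing it as a form whose type for $\Om$ has dimension at most $\dim V$ shows that $1/2$ is optimal.

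In the first part of Theorem B, a translate of $\phi$ is an eigenvector for the units of an order containing $\Z+C^{1/4}\Om$; see \cite[\S\S3.4--3.5]{Saha}. In the second part, a translate of $\phi$ is an eigenvector for the units of the order of elements that are diagonal modulo $C^{1/2}$. So Theorem A applies with $\dim\rho=1$ and $M=C^{1/4}$ or $M=C^{1/2}$.
\end{proof}

\subsection{Newforms on great circles}
In the next lemma $p\nmid2d$ and $q=p^n$ with $n\ge1$. Let $\beta\in\Z_p^\times$, and put $H=\mat01\beta0$ and $T_p=(\Z_p+\Z_pH)^\times$. For a character $\chi$ of $T_p$, let $P_\chi$ be the projection onto the $\chi$-eigenspace. Let $K^*$ be the group of elements of $K_p$ that are diagonal modulo $q^2$.

\begin{lemma}\label{l:new}
Let $\pi_p$ be unitary, with trivial central character and conductor $q^4$, and let $v$ be a $K^*$-fixed unit vector. Then $v$ is a sum of at most $2n+1$ vectors $v'$ with the following property. For some $q'$ with $q\mid q'\mid q^2$, the group $K_p(q')/K_p(q^2)$ acts on the span of $\pi_p(T_p)v'$ through a single character, and $\|P_\chi v'\|^2\le9/q'$ for every $\chi$.
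\end{lemma}

\begin{proof}
Decompose $v=\sum v_\xi$ according to the characters $x\mapsto\psi_p(q^{-2}\tr(\xi(x-1)))$ of $K_p(q)/K_p(q^2)$, where $\xi\in M_2(\Z/q\Z)$. Since $v$ is fixed by the diagonal matrices in $K_p$, only $\xi=\mat0bc0$ can occur. The sum of the terms with $p\mid c$ is fixed by $K^*$ and by $n(q^2/p)$, so it vanishes by newform theory. The same applies to $p\mid b$. The sum of the terms with a given value of $bc$ is $K^*$-fixed. By the uniqueness of the newvector, just one value occurs, and we lift it to $\Delta\in\Z_p^\times$. Thus
\[
v=\sum_{b\in(\Z/q\Z)^\times}v_b,\qquad \pi_p(a(r))v_b=v_{rb},\qquad\|v_b\|^2=1/\varphi(q),
\]
where $v_b$ belongs to $\xi_b=\mat0b{\Delta/b}0$. Averaging over $a(\Z_p^\times)$ maps the $\xi_b$-eigenspace of $\pi_p$ injectively to the line of $K^*$-fixed vectors. So this eigenspace is spanned by $v_b$.

Group the $b$ according to the exponent $i$ defined by $p^i=(\beta b^2-\Delta,q)$ and according to the class of $b$ modulo $p^i$. There are at most $2n+1$ groups. Let $v'$ be the sum of the $v_b$ in one group, and put $q'=q^2/p^i$. We have
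\[
H\xi_b-\xi_bH=(\Delta/b-\beta b)\mat100{-1}.
\]
So the $\xi_b$ in the group have a common reduction modulo $p^i$, and $T_p$ commutes with it. This gives the first assertion. The same identity shows that the stabilizer in $T_p$ of $\xi_b$ modulo $q$ is
\[
T'=\{x+yH\in T_p:\ y\equiv0\bmod q/p^i\},
\]
of index at least $2q/(3p^i)$. Therefore $T'$ acts on $v_b$ by a character $\chi_b$, and $\langle\pi_p(t)v_b,v_b\rangle=0$ for $t\in T_p\setminus T'$. It follows that $\|P_\chi v_b\|^2\le9/(4q')$, and that $P_\chi v_b=0$ unless $\chi$ restricts to $\chi_b$.

It remains to show that at most two $b$ in the group share the same $\chi_b$. This is clear if $i=n$. Otherwise let $b'=rb$ with $r\equiv1\bmod p^i$, and let $t=1+yH\in T'$. Then
\[
t^{-1}a(r)^{-1}t\,a(r)=1+y\,t^{-1}\bigl(a(r)^{-1}Ha(r)-H\bigr)\in K_p(q).
\]
We let this element act on $v_b$. Since a product of three antidiagonal matrices has trace zero, we get
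\[
\frac{\chi_{b'}(t)}{\chi_b(t)}=\psi_p\Bigl(\frac{y}{q^2(1-\beta y^2)}\cdot\frac{(b'-b)(\beta bb'-\Delta)}{bb'}\Bigr).
\]
If $\chi_{b'}=\chi_b$, then $qp^i$ divides $(b'-b)(\beta bb'-\Delta)$. The two factors are not both divisible by $p^{i+1}$, since $\beta b^2-\Delta$ is not. So one of them is divisible by $q$, and either alternative determines $b'$ modulo $q$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Normalize $\|\phi\|_2=1$, and apply Lemma \ref{l:new} at each $p\mid q$. This writes $\phi$ as a sum of $O(q^\eps)$ forms $\phi'$. Each comes with a modulus $q'$, where $q\mid q'\mid q^2$, and its $T$-eigencomponents satisfy $\|\phi'_\chi\|_2^2\ll q^\eps/q'$. Theorem \ref{t:main} applies with modulus $q'$ to every linear combination of the $\phi'_\chi$. These forms are orthogonal, so summing over those that are non-zero gives
\[
\int_T|\phi'(gt)|^2\,dt=\sum_\chi|\phi'_\chi(g)|^2\ll\frac{q^\eps}{q'}\sum_\chi\frac{|\phi'_\chi(g)|^2}{\|\phi'_\chi\|_2^2}\ll_{C_\infty}q^\eps(q')^{2\theta+\eps}\ll C^{\theta+\eps}.\qedhere
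\]
\end{proof}

\subsection{Preparations for the proof}\label{s:prep}
Let $\phi$ be as in Theorem \ref{t:main}. If $\pi$ is one-dimensional then $|\phi|$ is constant. So we assume that $\pi$ has a cuspidal Jacquet--Langlands lift $\sigma$.

Twisting by a unitary character of the reduced norm changes neither $|\phi|$ nor the hypotheses. We may therefore assume that the central character $\omega$ is trivial on $\R_{>0}$, and that $\pi$ has a non-zero $K(q^2)$-fixed vector. The analytic conductor of $\sigma$ is then $\ll(qC_\infty)^{O(1)}$. For $p\nmid dq$ the representation $\pi_p$ is unramified, so its $\SL_2(\Z_p)$-fixed vectors are $K_p$-fixed.

Replace $q$ by $8dq$, and let $S$ consist of $\infty$ and the primes dividing $q$. A subscript $S$ refers to the places in $S$, and a superscript $S$ to the remaining places. The form $\phi$ is $K_p$-fixed for $p\notin S$. By Lemma \ref{l:char}, for each $p\mid q$ there is $\xi_p\in q^{-2}\Om^0_p$ with
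\[
\pi(x)\phi=\psi_p(-\langle\xi_p,x\rangle)\phi\qquad(x\in K^1_p(q)).
\]
Put $\xi_\infty=-kw/(4\pi)$ and $R=A_0C_\infty^{1/2}$, where $A_0$ is a large constant. Then $|\xi_\infty|\le R^2$.

By compactness it suffices to bound $\phi(g)$ for $g$ in a fixed compact subset of $G(\A)$. Fix such a $g$, and write $\gamma^g=g^{-1}\gamma g$. From now on $X\preceq Y$ means $X\ll(qR)^\eps Y$.

\section{The theta integral}\label{s:theta}

\subsection{Test functions}
For $p\mid q$, let $f_p$ be the function on $G^1(\Q_p)$ that equals the character $\psi_p(\langle\xi_p,x\rangle)$ on $K^1_p(q)$ and vanishes elsewhere.

At the infinite place, fix a non-zero radial bump function $h_0\ge0$ supported in the unit ball of $D^0_\infty$. For $x\in\SL_2(\R)$ put
\[
h(x)=h_0(Rx^0)\,\psi_\infty(\langle\xi_\infty,x\rangle)
\]
if $\tr x>0$, and $h(x)=0$ otherwise. This function is invariant under conjugation by $\SO(2)$. The weight spaces of $\pi_\infty$ are one-dimensional, so $\phi$ is an eigenvector of $\pi(h)$.

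We claim that the eigenvalue has absolute value $\gg R^{-3}$. For $Y_1=\mat100{-1}$ and $Y_2=\mat0110$, the Casimir equation gives
\[
\|Y_1\phi\|_2^2+\|Y_2\phi\|_2^2=(4\lambda_\infty+k^2)\|\phi\|_2^2 .
\]
Hence $\|\psi_\infty(\langle\xi_\infty,Y\rangle)\pi(\exp Y)\phi-\phi\|_2\ll C_\infty^{1/2}|Y|\,\|\phi\|_2$ for $Y\in D^0_\infty$. Also $(\exp Y)^0=Y+O(|Y|^3)$. Thus on the support of $h$ we have $\psi_\infty(\langle\xi_\infty,x\rangle)\pi(x)\phi=\phi+O(\|\phi\|_2/A_0)$, and the claim follows.

Let $f_\infty(x)=R^3\int h(xy)\overline{h(y)}\,dy$, so that $\pi(f_\infty)=R^3\pi(h)\pi(h)^*$. If $x,y$ are near $1$ with $x^0=X/R$ and $y^0=Y/R$, then $(xy)^0=(X+Y)/R+R^{-2}E(X,Y)$. For bounded $X,Y$, the function $E$ and all its derivatives are bounded uniformly in $R$. Since $|\xi_\infty|\le R^2$, it follows that $f_\infty$ is supported near $1$ and has the form
\[
f_\infty(x)=f_0(Rx^0)\,\psi_\infty(\langle\xi_\infty,x\rangle),
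\]
with $f_0$ in a fixed bounded subset of $C_c^\infty(D^0_\infty)$.

Put $f=\prod_{v\in S}f_v$. For an automorphic representation $\pi'$ of $G(\A)$ with central character $\omega$, define
\[
J_{\pi'}=\sum_{\phi'}(\pi'(f)\phi')(g)\,\overline{\phi'(g)},
\]
where $\phi'$ runs over an orthonormal basis of the vectors fixed by $K_p$ for all $p\notin S$. The operator $\pi'(f)$ is positive, so $J_{\pi'}\ge0$. The group $\prod_{p\mid q}K^1_p(q)$ has volume $\gg q^{-3}$, so $\phi$ is an eigenvector of $\pi(f)$ with eigenvalue $\gg(qR)^{-3}$. Therefore
\begin{equation}\label{e:J}
|\phi(g)|^2\ll(qR)^3J_\pi\,\|\phi\|_2^2 .
\end{equation}

We now spread $f$ out along the centre. Fix a non-zero function $\alpha_0\ge0$ in $C_c^\infty(0,1)$, and for $z\in\Q_S^\times$ put
\[
\alpha(z)=\alpha_0(z_\infty-R)\prod_{p\mid q}1_{q^{-1}+\Z_p}(z_p).
\]
Squaring is injective on the support of $\alpha$. Define $\Phi_S$ on $D_S$ by $\Phi_S(zx)=\alpha(z)f(x)$ for $z$ in the support of $\alpha$ and $x\in G^1(\Q_S)$, and by zero elsewhere. Let $\Phi=\Phi_S\otimes\bigotimes_{p\notin S}1_{\Om_p}$.

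Define $u_1\in\A$ and $u_2\in D^0(\A)$ by
\[
(u_{1,\infty},u_{2,\infty})=(R,\ \xi_\infty/R),\qquad(u_{1,p},u_{2,p})=(q^{-1},\ q\xi_p)\quad(p\mid q),
\]
with all other components zero.

\begin{lemma}\label{l:translate}
We have $\Phi(y)=\psi(\langle y,u_2\rangle)\Phi^\circ(y-u_1)$, where $\Phi^\circ_\f$ is the characteristic function of $\widehat\Z\oplus\widehat\Om^0$, and $\Phi^\circ_\infty$ lies in a fixed bounded subset of $C_c^\infty(D_\infty)$.
\end{lemma}

\begin{proof}
For odd $p$ we have $\Om_p=\Z_p\oplus\Om_p^0$, which settles the primes outside $S$.

Let $p\mid q$. The support of $\Phi_p$ consists of the elements $y=q^{-1}+y'$ with $y'\in\Om_p$ and $\nr(1+qy')\in(1+q\Z_p)^2=1+2q\Z_p$. The last condition says that $\tr y'\in2\Z_p$, that is, $y'\in\Z_p\oplus\Om_p^0$. Write $y=zx$ as above. Then $\langle\xi_p,y\rangle=\langle\xi_p,y'\rangle\in q^{-2}\Z_p$ and $z^{-1}\in q+q^2\Z_p$. So $\psi_p(\langle\xi_p,x\rangle)=\psi_p(\langle q\xi_p,y\rangle)$.

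At $\infty$, write $y=R+t+X$ with $t\in\R$ and $X\in D^0_\infty$. Then $z=((R+t)^2+\nr X)^{1/2}$, and on the support
\[
\Phi^\circ_\infty(t+X)=\alpha_0(z-R)\,f_0(RX/z)\,\psi_\infty\Bigl(-\frac{(z-R)\langle\xi_\infty,X\rangle}{Rz}\Bigr).
\]
There $t$ and $X$ are bounded, as are $z-R$, $R/z$ and all their derivatives. The claim follows because $|\xi_\infty|\le R^2$.
\end{proof}

Let $r$ be the Weil representation of $\SL_2(\A)$ on the Schwartz space of $D(\A)$ \cite{JL}. It is given by
\[
r(n(b))\Phi(x)=\psi(b\nr x)\Phi(x),\qquad r(t(y))\Phi(x)=|y|^2\Phi(yx),
\]
and at each place $w$ acts, up to sign, by the Fourier transform for $\psi(\langle\cdot,\cdot\rangle)$. These formulas show that conjugation by $r(s)$ sends the operator $\Phi^\circ\mapsto\psi(\langle\cdot,u_2\rangle)\Phi^\circ(\cdot-u_1)$ to another such operator, up to a scalar of modulus one, with the column vector $(u_2,u_1)^t$ multiplied by $s$. In particular, if $s$ has bottom row $(c,c')$, then
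\begin{equation}\label{e:cov}
|r(s)\Phi(x)|=|r(s)\Phi^\circ(x-cu_2-c'u_1)| .
\end{equation}

The Kirillov model of $\sigma_v$ contains $C_c^\infty(\Q_v^\times)$, and $\|W_v\|^2=\int|W_v(a(y))|^2d^\times y$ is an invariant norm on it. So there is a Whittaker function $W=W_S\otimes W^S$ for $\sigma$ as follows. The factor $W^S$ is spherical with $W^S(1)=1$. The factor $W_S$ satisfies $W_S(a(z^2))=\alpha(z)\omega_S(z)$ for $z$ in the support of $\alpha$, and $W_S(a(y))=0$ for all other $y$. With $\vol(\Z_p^\times)=1$ we have
\begin{equation}\label{e:Wnorm}
\|W_S\|^2\preceq(qR)^{-1}.
\end{equation}
Put
\[
\Theta(s)=\sum_{\gamma\in D}r(s)\Phi(\gamma^g),\qquad F(s)=\sum_{n\in\Q^\times}W(a(n)s),\qquad\I=\int_{\SL_2(\Q)\backslash\SL_2(\A)}\Theta(s)\overline{F(s)}\,ds,
\]
where $ds$ is the probability measure. The integrand decays rapidly because $F$ is a cusp form. Its constant term is
\[
\mathcal C(s)=\sum_{\gamma\in D\setminus\{0\}}r(s)\Phi(\gamma^g)\,\overline{W(a(\nr\gamma)s)} .
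\]

\subsection{The spectral expansion}

\begin{proposition}\label{p:lower}
We have $qR\,J_\pi\preceq|\I|$.
\end{proposition}

\begin{proof}
View $\mathcal E=\{\pm1\}^S$ as a central subgroup of $\SL_2(\A)$, and place $y>0$ at the infinite place. Long closed horocycles equidistribute \cite{Sarnak}, so
\[
|\mathcal E|\,\I=\lim_{y\to0}\sum_{\varepsilon\in\mathcal E}\mathcal C(t(\sqrt y)\varepsilon).
\]
Replace $\gamma$ by $\gamma/q$ in $\mathcal C$. By the support of $W$, only those $\gamma$ contribute for which $m=\nr\gamma$ is a positive integer congruent to $1$ modulo $2q$. Let $\mu\in\Q_S^\times$ be the square root of $m$ that is positive at $\infty$ and lies in $1+q\Z_p$ for $p\mid q$. Put $V(x)=\alpha_0(\sqrt x/q-R)^2$. Since $W^S(a(m))=\lambda(m)/\sqrt m$ and $\omega_S(q)=1$, the sum over $\varepsilon$ equals
\[
y\sum_{m\equiv1\,(2q)}V(ym)\frac{\overline{\lambda(m)}}{\sqrt m}\,\mathcal K_m,\qquad
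\mathcal K_m=\sum_{\substack{\nr\gamma=m\\ \gamma^g\in\Om_p\ (p\notin S)}}\ \sum_{\varepsilon\in\mathcal E}\omega_S(\varepsilon\mu)^{-1}f(\varepsilon\mu^{-1}\gamma^g).
\]

We identify $\mathcal K_m$ with an automorphic kernel. Define $f_m$ on $G(\A)$ by $f_m(zx)=\omega(z)^{-1}f(x_S)$ when $z\in\A^\times$, $x_S$ lies in the support of $f$, and $x_p\in\Om_p$ has norm in $m\Z_p^\times$ for each $p\notin S$. Set $f_m=0$ elsewhere. This is well defined because the translates of the support of $f$ by $\mathcal E$ are disjoint. If $f_m(\gamma^g)\ne0$ with $\gamma\in G(\Q)$, then $\nr(\gamma)/m$ is positive and has even valuation at every prime. So the class of $\gamma$ in $G'(\Q)$ has exactly two representatives of norm $m$. The pre-trace formula now gives
\[
\mathcal K_m=2\sum_{\gamma\in G'(\Q)}f_m(\gamma^g)=2\sqrt m\sum_{\pi'}\lambda_{\pi'}(m)J_{\pi'},
\]
where $\lambda_{\pi'}(m)$ is the normalized Hecke eigenvalue, and $\lambda_\pi=\lambda$. Hence
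\begin{equation}\label{e:limit}
\I=\frac2{|\mathcal E|}\lim_{y\to0}\sum_{\pi'}J_{\pi'}\cdot y\sum_{m\equiv1\,(2q)}\lambda_{\pi'}(m)\overline{\lambda(m)}\,V(ym).
\end{equation}

Detect the congruence by Dirichlet characters $\chi$ modulo $2q$. We have
\[
\sum_m\chi(m)\lambda_{\pi'}(m)\overline{\lambda(m)}m^{-s}=\frac{L^S(s,(\pi'\otimes\chi)\times\tilde\pi)}{L^S(2s,\chi^2)} .
\]
By Rankin--Selberg theory this is holomorphic for $\Re s\ge3/4$, apart from a simple pole at $s=1$ when $\pi'\otimes\chi\cong\pi$. (For one-dimensional $\pi'$ the numerator is a product of two shifted $L$-functions of twists of $\tilde\sigma$, and is entire.) When there is a pole, its residue is
\[
\mathcal R=\operatorname*{Res}_{s=1}\sum_{(m,q)=1}|\lambda(m)|^2m^{-s},
\]
and $1\preceq\mathcal R$ by the theorem of Hoffstein and Lockhart \cite{HL}.

Apply Mellin inversion and move the contour to $\Re s=3/4$. The remaining integral contributes $O(y^{1/4})$ to the coefficient of $J_{\pi'}$ in \eqref{e:limit}. The constant depends on $\pi$, $q$ and $R$, and polynomially on the Laplace eigenvalue of $\pi'$. Since $f$ is smooth, $J_{\pi'}$ decays faster than any power of that eigenvalue. So we can pass to the limit term by term:
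\[
\I=\frac{2\mathcal R}{|\mathcal E|\,\varphi(2q)}\int_0^\infty V(x)\,dx\ \sum_{\pi'}J_{\pi'}\,\#\{\chi\bmod2q:\ \pi'\otimes\chi\cong\pi\}.
\]
All terms are non-negative, and we keep only $\pi'=\pi$. The result follows because $\int V\gg q^2R$ and $|\mathcal E|\preceq1$.
\end{proof}

\subsection{Unfolding}

\begin{proposition}\label{p:upper}
We have $|\I|\preceq(qR)^{-1+2\theta}$.
\end{proposition}

\begin{proof}
The function $(2\pi|v|^2-1)e^{-\pi|v|^2}$ on $\R^2$ is the negative of its Fourier transform. A lattice of covolume one in $\R^2$ is a rotation of its dual, so by Poisson summation this function sums to $1$ over the non-zero points of any such lattice. In other words,
\[
\eta(y)=\sum_{j\ge1}(2\pi j^2/y-1)e^{-\pi j^2/y}
\quad\text{satisfies}\quad
\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\Z)}\eta(\Im\gamma z)=\tfrac12
\]
for all $z$ in the upper half-plane. Since $\int_\R(2\pi x^2-1)e^{-\pi x^2}dx=0$, Poisson summation in $j$ shows that $\eta$ is bounded. Thus $\eta(y)\ll_A\min(1,y^A)$.

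Insert this identity into $\I$ and unfold. With $\mathbf K=\SO(2)\times\SL_2(\widehat\Z)$, we find that $\I$ is an absolute constant times
\[
\int_0^\infty\int_{\mathbf K}\eta(y)\,\mathcal C(t(\sqrt y)\kappa)\,d\kappa\,\frac{dy}{y^2}.
\]
By Lemma \ref{l:translate} there is a fixed integer $c_0\mid(2d)^\infty$ with the following property. Uniformly for $\kappa\in\mathbf K$, the function $r(\kappa)\Phi^\circ(x)$ is $O_A((1+|x_\infty|)^{-A})$, and it vanishes unless $x_\f\in c_0^{-1}(\widehat\Z\oplus\widehat\Om^0)$.

Write $\gamma=t+X$ with $t\in\Q$ and $X\in D^0$, and let $(c,c')$ be the bottom row of $\kappa$. For $Q\ge1$, let $E_Q(\gamma)$ be the set of $(y,\kappa)$ with $y\ge1/Q$ and
\begin{align}
|\sqrt y\,t-c'_\infty R|&\le Q,&|\sqrt y\,X^g_\infty-c_\infty u_{2,\infty}|&\le Q,\label{e:arch}\\
t-c'_\f u_{1,\f}&\in c_0^{-1}\widehat\Z,&X^g_\f-c_\f u_{2,\f}&\in c_0^{-1}\widehat\Om^0.\label{e:fin}
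\end{align}
By \eqref{e:cov}, $|\I|\ll_A\sum_QQ^{-A}\I_Q$, where $Q$ runs over the powers of two and
\[
\I_Q=\sum_{\gamma\ne0}|W^S(a(\nr\gamma))|\int_{E_Q(\gamma)}|W_S(a(y\nr\gamma)\kappa)|\,d\kappa\,\frac{dy}y .
\]
So it suffices to prove that $\I_Q\preceq Q^{O(1)}(qR)^{-1+2\theta}$.

Put $U_\infty=\max(1,|u_{2,\infty}|)$, let $U_\f$ be the order of $u_{2,\f}$ in $D^0(\A_\f)/\widehat\Om^0$, and put $U=U_\infty U_\f$. Our bounds on the $\xi_v$ give
\begin{equation}\label{e:U}
U_\infty\le R,\qquad U_\f\mid q .
\end{equation}

\emph{Step 1: the lattice points.} Suppose that $E_Q(\gamma)$ is not empty. Then $X^g_\infty$ lies within $Q^{3/2}$ of the segment $[-Q^{1/2},Q^{1/2}]\,u_{2,\infty}$, and $X^g_\f\in\widehat\Z u_{2,\f}+c_0^{-1}\widehat\Om^0$. This region is covered by $O(Q^{O(1)}U)$ translates of a fixed compact subset of $D^0(\A)$. Each translate contains $O(1)$ points of $g^{-1}D^0g$, because $g$ lies in a fixed compact set. So there are $O(Q^{O(1)}U)$ choices for $X$.

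Moreover $\tau=c_0qt$ and $\delta=(c_0q)^2\nr X$ are integers. Since $D$ is a division algebra,
\[
0<|\tau^2+\delta|=(c_0q)^2|\nr\gamma|\ll(Q^2qR)^2 .
\]
By \eqref{e:arch} we also have $y|\nr\gamma|\ll(QR)^2$. Hence $y$ lies in one of $O(\log(QqR))$ dyadic intervals $[Y,2Y]$.

\emph{Step 2: the integral at infinity.} For fixed $\gamma$ the set $E_Q(\gamma)$ is a product of local sets, and $W_S$ is a pure tensor. Fix a dyadic interval. The map $(y,\kappa_\infty)\mapsto\sqrt{Y/y}\,(c_\infty,c'_\infty)$ identifies $[Y,2Y]\times\SO(2)$ with a fixed annulus in $\R^2$, and carries $d\kappa_\infty\,dy/y$ to a measure comparable to area. Conditions \eqref{e:arch} confine the image to a rectangle with sides $O(Q/U_\infty)$ and $O(Q/R)$. So the domain has measure $O(Q^2/(RU_\infty))$. By \eqref{e:U}, $\kappa_\infty$ is confined to a set of measure $O(Q/U_\infty)$. For every $\kappa_\infty$,
\[
\int_0^\infty|W_\infty(a(y\nr\gamma)\kappa_\infty)|^2\frac{dy}y\le\|W_\infty\|^2 .
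\]
By the Cauchy--Schwarz inequality, the integral of $|W_\infty|$ over the domain is
\[
\ll\Bigl(\frac{Q^2}{RU_\infty}\Bigr)^{1/2}\Bigl(\frac Q{U_\infty}\Bigr)^{1/2}\|W_\infty\|=\frac{Q^{3/2}\|W_\infty\|}{R^{1/2}U_\infty}.
\]

\emph{Step 3: the integral at the primes dividing $q$.} Let $E\subseteq\prod_{p\mid q}\SL_2(\Z_p)$ be the set cut out by \eqref{e:fin}, and let $W_q=\prod_{p\mid q}W_p$. There are $O(1)$ possibilities for $c'$ modulo $q$ and for $c$ modulo $U_\f$. Hence $\vol(E)\ll1/(qU_\f)$.

Let $E^*$ be the union of the sets $t(b)E$ over $b\in\prod_{p\mid q}\Z_p^\times$. By \eqref{e:U}, the bottom rows of the elements of $E^*$ represent $O(1)$ points of $\mathbb P^1(\Z/U_\f\Z)$. Hence $\vol(E^*)\ll1/U_\f$. Since $E^*$ is invariant under the $t(b)$,
\[
\int_{E^*}|W_q(a(\nr\gamma)\kappa)|^2d\kappa=\int_{E^*}\int|W_q(a(b^2\nr\gamma)\kappa)|^2\,d^\times b\,d\kappa\preceq\vol(E^*)\|W_q\|^2 .
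\]
The Cauchy--Schwarz inequality gives
\[
\int_E|W_q(a(\nr\gamma)\kappa)|\,d\kappa\preceq\frac{\|W_q\|}{q^{1/2}U_\f}.
\]

\emph{Step 4: summation.} We have $|W^S(a(\nr\gamma))|=|\lambda(m)|/\sqrt m$ with $m=(\tau^2+\delta)^\flat$. For each $X$, Proposition \ref{p:quad} shows that the sum of this quantity over $\tau$ is $\preceq Q^{O(1)}(qR)^{2\theta}$. Combining the three steps with \eqref{e:Wnorm}, we obtain
\[
\I_Q\preceq Q^{O(1)}\cdot U\cdot(qR)^{2\theta}\cdot\frac{\|W_S\|}{(qR)^{1/2}U}\preceq Q^{O(1)}(qR)^{-1+2\theta}.\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}
Propositions \ref{p:lower} and \ref{p:upper} give $J_\pi\preceq(qR)^{-2+2\theta}$. By \eqref{e:J},
\[
|\phi(g)|^2\preceq(qR)^{1+2\theta}\|\phi\|_2^2 .
\]
Since $R\asymp C_\infty^{1/2}$, and $q$ was changed only by the factor $8d$ in \S\ref{s:prep}, this proves Theorem \ref{t:main}.\qed

\begin{thebibliography}{99}

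\bibitem{AssingToma} E. Assing and R. Toma, \emph{The orbit method in number theory through the sup-norm problem for $\GL(2)$}, arXiv:2503.06224.

\bibitem{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, Ann. of Math. 140 (1994).

\bibitem{HNS} Y. Hu, P. D. Nelson and A. Saha, \emph{Some analytic aspects of automorphic forms on $\GL(2)$ of minimal type}, Comment. Math. Helv. 94 (2019).

\bibitem{HuSaha} Y. Hu and A. Saha, \emph{Sup-norms of eigenfunctions in the level aspect for compact arithmetic surfaces, II: newforms and subconvexity}, arXiv:1905.06295.

\bibitem{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem{KNS} I. Khayutin, P. D. Nelson and R. S. Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem II}, arXiv:2207.12351.

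\bibitem{KS} I. Khayutin and R. S. Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem I}, arXiv:2009.07194.

\bibitem{Kim} H. H. Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, with appendices by D. Ramakrishnan and by H. H. Kim and P. Sarnak, J. Amer. Math. Soc. 16 (2003).

\bibitem{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).

\bibitem{Marshall} S. Marshall, \emph{Local bounds for $L^p$ norms of Maass forms in the level aspect}, Algebra Number Theory 10 (2016).

\bibitem{MarshallGeod} S. Marshall, \emph{Geodesic restrictions of arithmetic eigenfunctions}, Duke Math. J. 165 (2016).

\bibitem{NelsonEval} P. D. Nelson, \emph{Evaluating modular forms on Shimura curves}, Math. Comp. 84 (2015).

\bibitem{NelsonQuad} P. D. Nelson, \emph{Quadratic Hecke sums and mass equidistribution}, arXiv:2001.08704.

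\bibitem{NV} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, arXiv:1805.07750.

\bibitem{Saha} A. Saha, \emph{Sup-norms of eigenfunctions in the level aspect for compact arithmetic surfaces}, arXiv:1812.01572.

\bibitem{Sarnak} P. Sarnak, \emph{Asymptotic behavior of periodic orbits of the horocycle flow and Eisenstein series}, Comm. Pure Appl. Math. 34 (1981).

\bibitem{Steiner} R. S. Steiner, \emph{Sup-norm of Hecke--Laplace eigenforms on $S^3$}, arXiv:1811.03949.

\bibitem{Templier} N. Templier, \emph{On the sup-norm of Maass cusp forms of large level}, Selecta Math. 16 (2010).

\end{thebibliography}

\end{document}
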